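\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,top=2.5cm,right=3cm,bottom=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The diameter of a random cover of a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a uniformly random cover of degree $n$ of a fixed closed
orientable hyperbolic surface. We prove that, with probability tending
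to $1$, the diameter of $X$ is $\log n+\log\log n+O(1)$. If the
hyperbolic metric on the base is replaced by an arbitrary Riemannian
metric, of volume entropy $h$, then the diameter is
$(1+o(1))h^{-1}\log n$. Both upper bounds come from the fact that any
two balls of area at least $C\sqrt{n\log n}$ lie within a bounded
distance of each other. The proofs use a switching operation on covers,
performed along pairs of long closed geodesics.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected oriented hyperbolic surface, let
$o\in\Sigma$, and put $\Gamma=\pi_1(\Sigma,o)$. The covers of $\Sigma$
of degree $n$, with the points over $o$ labelled $1,\dots,n$,
correspond to the homomorphisms $\phi:\Gamma\to S_n$. A {\em random
cover} $X$ is obtained by choosing $\phi$ uniformly from the finite set
$\Hom(\Gamma,S_n)$. An event holds {\em asymptotically almost surely}
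(a.a.s.) if its probability tends to $1$ as $n\to\infty$ with $\Sigma$
fixed. The hyperbolic metric lifts to $X$, and so does any other
Riemannian metric $\mm$ on $\Sigma$. We denote the resulting diameters
by $\diam X$ and $\diam_\mm X$. The {\em volume entropy} $h>0$ of $\mm$
is the exponential growth rate of the area of $\mm$-balls in the
universal cover. It equals $1$ for the hyperbolic metric.

Random covers are a standard analogue of random regular graphs.
Bollob\'as and Fernandez de la Vega~\cite{BF} showed that a random
$d$-regular graph on $n$ vertices a.a.s.\ has diameter
$\log_{d-1}(n\log n)+O(1)$. For random covers, much is known about the
local geometry~\cite{MP} and the spectrum~\cite{MNP,MPvH,HMT}, but even
the leading term of the diameter has been missing. The near-optimal
spectral gap of Magee, Puder and van Handel~\cite{MPvH} shows, by a
standard argument (see~\cite{GK}), that most pairs of points are at
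distance $(1+o(1))\log n$. For the diameter it gives $(2+o(1))\log n$,
and we know of no better bound. The graph case suggests that the
spectral gap cannot decide the question, since there are Ramanujan
graphs of diameter at least $(\frac43-o(1))\log_{d-1}n$~\cite{Sar}.

Asymptotic results are available for surfaces assembled from random
graphs~\cite{BCP,BCP2,Mat}. In this way Budzinski, Curien and
Petri~\cite{BCP} proved that the least diameter of a closed hyperbolic
surface of genus $\kappa$ is asymptotic to $\log\kappa$, and Mathien
and Petri~\cite{MatP} sharpened the upper bound to
$\log\kappa+25\log\log\kappa+O(1)$. Recently Cai and Luo~\cite{CL}
showed that every $\Sigma$ has some sequence of covers with diameter
asymptotic to the logarithm of the genus. We show that almost all
covers have this property, find the second term, and obtain the first
term without any assumption on curvature.

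\begin{theorem}\label{main}
Let $X$ be a random cover of $\Sigma$ of degree $n$.
\begin{itemize}
\item[(i)] There is a constant $C=C(\Sigma)$ such that a.a.s.
$$|\diam X-\log n-\log\log n|\le C .$$
\item[(ii)] For every Riemannian metric $\mm$ on $\Sigma$, with volume
entropy $h$, and every $\eps>0$, a.a.s.
$$|\diam_\mm X-h^{-1}\log n|\le\eps\log n .$$
\end{itemize}
\end{theorem}

For example, covers of an arithmetic surface of genus $2$ give, in every
genus $\kappa\ge2$, an arithmetic surface of diameter at most
$\log\kappa+\log\log\kappa+O(1)$.

The lower bound in (ii) needs no randomness: an $\mm$-ball of radius $r$
contains at most $e^{(h+o(1))r}$ of the $n$ points over $o$. Both upper
bounds are deduced from the following theorem.

\begin{theorem}\label{join}
For every Riemannian metric $\mm$ on $\Sigma$ there is a constant $C$
such that a.a.s.\ the following holds for all $x,y\in X$ and $r,s\ge0$.
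If the balls $B_\mm(x,r)$ and $B_\mm(y,s)$ both have area at least
$C\sqrt{n\log n}$, then $d_\mm(x,y)\le r+s+C$.
\end{theorem}

We follow the approach of Benjamini, Hoppen, Ofek, Pra\l at and
Wormald~\cite{BHOPW} to geodesics in random regular graphs, which builds
on~\cite{BF}. They grow neighbourhoods of two vertices to size about
$\sqrt n$ and count the joins between them. When $\mu$ joins are
expected, there are none with probability about $e^{-\mu}$. They then
find long cycles through prescribed vertices, and exclude short-cuts on
these cycles by a first moment argument. We use both ideas, but in the
opposite order.

The reason is that the pairing model is not available here. Because of
the relation in $\Gamma$, a cover cannot be exposed one independent edge
at a time, and exchanging two edges does not produce another cover.
Instead we take two long simple closed geodesics of $X$ that have the
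same projection to $\Sigma$ and have no short-cuts. We cut along both
and reglue them crosswise. This gives another cover, and the geodesics
can be chosen so that the operation creates or destroys one join. The
probability of having no join is then estimated by double counting, as
in the switching method for regular graphs (see~\cite{MW}).

Section~\ref{arcs} contains estimates for numbers of geodesic arcs. The
switching is set up in Section~\ref{twins}. Theorem~\ref{join} and the
upper bounds in Theorem~\ref{main} are proved in Section~\ref{upper},
and the lower bound in (i) in Section~\ref{lower}. We close with some
questions in Section~\ref{final}.

\section{Numbers of geodesic arcs}\label{arcs}

Put $L=\log n$. We always assume that $n$ is large. The letters $c$ and
$C$ denote positive constants that may change from line to line. They
depend only on $\Sigma$, and in Section~\ref{upper} also on $\mm$.
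Lengths, distances, areas and closed balls are hyperbolic unless marked
with $\mm$, and $\HH$ is the hyperbolic plane. The distribution of the
unlabelled cover does not depend on $o$, so we choose $o$ to lie on no
closed geodesic. Let $F\subset X$ be the fibre over $o$.

Let $\eta$ be the smaller of $1$ and the systole of $\Sigma$. In every
cover of $\Sigma$, each fibre is $\eta$-separated and open balls of
radius $\eta/2$ are embedded. The {\em size} of a subset of a cover is
the least number of unit balls covering it. The $t$-neighbourhood of a
set $E$ has size at most $Ce^t\size(E)$, and an $\eta$-separated subset
of $E$ has at most $C\size(E)$ points. We use two standard facts about a
triangle in $\HH$ with sides $a_1,a_2,a_3$, where the first two meet at
a vertex $z$ at an angle at least $\theta$:
\begin{equation}\label{triangle}
a_3\ge a_1+a_2-C(\theta),\qquad
d(z,\text{third side})\le\tfrac12(a_1+a_2-a_3)+C .
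\end{equation}

An {\em arc} is a geodesic segment, not necessarily simple or shortest.
Let $N(x,y;t)$ be the number of arcs of length at most $t$ from $x$ to
$y$. Equivalently, it is the number of homotopy classes of paths of
length at most $t$ from $x$ to $y$. Put $N^*(x;t)=N(x,x;t)-1$.

The {\em pair cover} $\hX$ consists of the ordered pairs of distinct
points of $X$ with the same image in $\Sigma$. It covers $\Sigma$ with
degree $n(n-1)$, and each coordinate is a covering map $\hX\to X$. For a
finite cover $Y$, let $\lambda_1(Y)$ be the infimum of
$\|\nabla f\|^2/\|f\|^2$ over nonzero functions of mean zero. It is
positive exactly when $Y$ is connected, and
$\lambda_1(X)\ge\lambda_1(\hX)$.

We rely on the following known results. Here $|g|$ is the word length of
$g\in\Gamma$ in the standard generators, and $\fix(g)$ is the number of
fixed points of $\phi(g)$.
\begin{itemize}
\item[(A)] There is $K\ge1$ such that for each $g\in\Gamma$ and each
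integer $q\ge\max(|g|,2)$, some polynomial $f$ of degree at most $q$
satisfies $|n^{-1}\E\fix(g)-f(1/n)|\le(Kq)^{Kq}n^{-q}$ for all
$n\ge Kq^K$ \cite{MPvH}. For fixed $g\ne1$, $\E\fix(g)$ is bounded as
$n\to\infty$ \cite{MP}.
\item[(B)] For each fixed $a\in\mathbb C[\Gamma]$, the norm of $\phi(a)$
on the functions of mean zero on $F$ converges in probability to the
norm of $a$ on $\ell^2(\Gamma)$ \cite{MPvH}.
\item[(C)] There is $b>0$ such that a.a.s.\ the Laplacian of $X$, on the
orthogonal complement of the functions lifted from $\Sigma$, has no
eigenvalue below $\frac14-Cn^{-b}$ \cite{HMT}.
\item[(D)] The Schreier graph of two independent uniform elements of
$S_n$, acting on ordered pairs of distinct points, a.a.s.\ has edge
expansion bounded below by a positive constant \cite{FJRST,BC}.
\end{itemize}

The first lemma follows from (A) by the polynomial method of~\cite{CGTvH}.

\begin{lemma}\label{fixlemma}
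For all $g\ne1$ and all $n$, we have $\E\fix(g)\le C|g|^C$.
\end{lemma}

\begin{proof}
Take $q=\max(|g|,2)$ in (A), and let $n_0=\lceil(Kq)^K\rceil+4q^2$. For
$n\ge n_0$ the error in (A) is at most $n_0/n$, so $|f(1/n)|\le2$. Also
$f(0)=0$. Let $M$ be the maximum of $|f|$ on $[0,1/n_0]$. The Markov
brothers' inequality gives $|f'|\le2q^2n_0M$ on this interval. Each
point of the interval is within $n_0^{-2}$ of some $1/n$ with
$n\ge n_0$, so $M\le2+M/2$. Thus $M\le4$, and
$\E\fix(g)\le8q^2n_0+n_0$ for $n\ge n_0$. For $n<n_0$ this is trivial.
\end{proof}

\begin{lemma}\label{good}
There are constants $\lambda,K_0>0$ such that a.a.s.
\begin{equation}\label{gooddef}
\lambda_1(\hX)\ge\lambda\qquad\text{and}\qquad
\sum_{x\in F}N^*(x;t)\le L^{K_0}e^t\quad(0\le t\le2L).
\end{equation}
\end{lemma}

\begin{proof}
Fix a lift $\tilde o\in\HH$ of $o$. The sum in~\eqref{gooddef} is the
sum of $\fix(g)$ over the $O(e^t)$ elements $g\ne1$ with
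$d(\tilde o,g\tilde o)\le t$. These have $|g|\le CL$. The second
assertion follows from Lemma~\ref{fixlemma} and Markov's inequality,
applied for each integer $t\le2L+1$.

For the first, let $\kappa$ be the genus of $\Sigma$, and let $a_1,b_1$
be the first two standard generators. Put
$\zeta(s)=\sum_\chi\chi(1)^{-s}$, where $\chi$ runs over the irreducible
characters of $S_n$. It is known that $\zeta(2)\to2$ (see~\cite{LS}). By
Frobenius's formula, a product of $j$ commutators of independent uniform
permutations has density $f_j=\sum_\chi\chi(1)^{1-2j}\chi$ with respect
to the uniform distribution. Hence $(\phi(a_1),\phi(b_1))$ has density
$f_{\kappa-1}([a,b])/\zeta(2\kappa-2)\le f_{\kappa-1}([a,b])$ at
$(a,b)$. An event of probability $\eps$ for uniform $(a,b)$ therefore
has probability at most
$$2\eps+\big\langle|f_{\kappa-1}-1-\sgn|,\,f_1\big\rangle
\le2\eps+\sqrt{(\zeta(2)-2)\zeta(2)}=2\eps+o(1)$$
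for $(\phi(a_1),\phi(b_1))$. By (D), the Schreier graph of $\Gamma$ on
ordered pairs a.a.s.\ has expansion bounded below. By the comparison
theorem of Brooks and Burger~\cite{Br,Bu}, a lower bound on the
expansion of a Schreier graph of $\Gamma$ gives a lower bound,
independent of the degree, on $\lambda_1$ of the corresponding cover.
Here that cover is $\hX$.
\end{proof}

We call $X$ {\em good} if it satisfies~\eqref{gooddef}. Every point is
within $\diam\Sigma$ of $F$. So for good $X$ and $t\le L$,
\begin{equation}\label{thin}
\size\{z\in X: N^*(z;t)\ge1\}\le CL^{K_0}e^t .
\end{equation}

The next lemma is the usual spectral estimate for lattice points;
compare~\cite{GK}.

\begin{lemma}\label{count}
For each $\lambda'>0$ there are $\beta,c,C>0$ with the following
property. Let $Y$ be a cover of $\Sigma$ of degree $\nu$ with
$\lambda_1(Y)\ge\lambda'$. For $\eta$-separated sets $\cP,\cQ\subset Y$
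and $t\ge0$,
$$\sum_{p\in\cP,\,q\in\cQ}N(p,q;t)\le
Ce^t\Big(\frac{|\cP||\cQ|}{\nu}+e^{-\beta t}\sqrt{|\cP||\cQ|}\Big).$$
Moreover, $N(p,q;t)\ge e^t(c/\nu-Ce^{-\beta t})$ for all $p,q\in Y$ and
$t\ge2$.
\end{lemma}

\begin{proof}
Let $A_t$ be the integral operator on $Y$ with kernel
$N(\cdot,\cdot;t)$. It multiplies a Laplace eigenfunction by
$2\pi\int_0^t\varphi(u)\sinh u\,du$, where $\varphi$ is the spherical
function with the same eigenvalue. For constants this factor is
$2\pi(\cosh t-1)$. For eigenvalues at least $\lambda'$ we have
$|\varphi(u)|\le Ce^{-\beta u}$ with some $\beta\in(0,\frac12)$, so the
factor is $O(e^{(1-\beta)t})$.

Let $f$ and $f'$ be the indicators of the open $(\eta/2)$-neighbourhoods
of $\cP$ and $\cQ$, and let $a$ be the area of a disc of radius
$\eta/2$. Then
$$a^2\sum_{p,q}N(p,q;t-1)\le\langle A_tf,f'\rangle
\le a^2\sum_{p,q}N(p,q;t+1).$$
Splitting $f$ and $f'$ into their constant parts and parts of mean zero
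gives both assertions.
\end{proof}

A {\em random ray} from a point is the unit speed geodesic leaving it in
a uniformly random direction.

\begin{cor}\label{ray}
Let $Y$ be as in Lemma~\ref{count}, let $\cP\subset Y$ be nonempty and
$\eta$-separated, and let $1\le t_0\le t_1$. The probability that a
random ray from a uniform point of $\cP$ visits a set $E$ during
$[t_0,t_1]$ is at most
$$C\Big(\frac{t_1\size(E)}{\nu}
+e^{-\beta t_0}\sqrt{\size(E)/|\cP|}\Big).$$
\end{cor}

\begin{proof}
A random ray in $\HH$ visits a given unit ball during $[t,t+1]$ with
probability $O(e^{-t})$. Let $\cQ$ be a maximal $\eta$-separated subset
of $E$. Then a random ray from $p$ visits $E$ during $[t,t+1]$ with
probability at most $Ce^{-t}\sum_{q\in\cQ}N(p,q;t+2)$. Average over $p$,
apply Lemma~\ref{count}, and sum over integers $t$.
\end{proof}

\section{Twin geodesics}\label{twins}

We use three scales,
$$w=L^{1/5},\qquad R=L^{2/5},\qquad D=L^{3/5}.$$
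A point $z\in X$ is {\em thick} if $N^*(z;D)=0$. By~\eqref{thin}, in a
good cover the points that are not thick form a set of size $n^{o(1)}$.

A {\em twin} is an oriented closed geodesic $\gamma=(\gamma_1,\gamma_2)$
of $\hX$, of length $|\gamma|$. Its two {\em curves} $\gamma_1$ and
$\gamma_2$ are closed geodesics of $X$ with the same projection to
$\Sigma$. The {\em collar} of $\gamma_a$ is the map sending
$(t,u)\in(\mathbb R/|\gamma|\mathbb Z)\times(-w,w)$ to the point at
signed distance $u$ along the normal at $\gamma_a(t)$. A finite family
of twins is {\em wide} if the collars of all its curves are injective
and have disjoint images. In particular the curves are then simple and
disjoint.

To {\em switch} $X$ along a wide family, cut it along all the curves.
For each twin, glue the left side of $\gamma_1$ to the right side of
$\gamma_2$, matching equal parameters, and call the seam $\gamma_1'$.
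Likewise glue the left side of $\gamma_2$ to the right side of
$\gamma_1$ to form $\gamma_2'$. The gluings commute with the projection
to $\Sigma$, so the result $X'$ is a cover of degree $n$. The curves
miss $F$, so $X'$ inherits the labels. The twins
$\gamma'=(\gamma_1',\gamma_2')$ form a wide family in $X'$, and
switching along it restores $X$ and the original family. Thus
{\em switching is an involution on pairs consisting of an element of
$\Hom(\Gamma,S_n)$ and a wide family in its cover}.

\begin{lemma}\label{gap}
There is $\lambda'\in(0,\lambda]$ such that
$\lambda_1(\widehat{X'})\ge\lambda'$ whenever $X'$ is obtained by
switching a good cover $X$ along a wide family.
\end{lemma}

\begin{proof}
Let $f$ be a smooth function on $\widehat{X'}$ with mean zero and
$\|f\|=1$, and put $\mathcal E=\|\nabla f\|^2$. For $a=1,2$, let $W_a$
be the preimage of the seams under the $a$th coordinate map. Each $W_a$
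is a union of closed geodesics with disjoint embedded collars.

On a half collar the area element is $\cosh u\,du\,dt$. If $0\le u\le1$
and $w-1\le u'<w$, the Cauchy--Schwarz inequality and
$\int_0^\infty du/\cosh u=\pi/2$ give
$$f(t,u)^2\le2f(t,u')^2+\pi\int_0^w|\nabla f(t,s)|^2\cosh s\,ds .$$
Let $I$ be the integral of $f^2$ over the $1$-neighbourhood of
$W_1\cup W_2$. Integrating the last inequality over $t$, $u$ and $u'$,
for each $W_a$ separately, yields $I\le C(\mathcal E+e^{-w})$.

Let $\psi=\min(1,d(\cdot,W_1\cup W_2))$. The complement of $W_1\cup W_2$
is naturally identified with an open subset of full measure of $\hX$,
and $\psi f$ extends by zero to a Lipschitz function on $\hX$. We have
$\|\nabla(\psi f)\|^2\le2\mathcal E+2I$, and the distance from $\psi f$
to the constants is at least $1-\sqrt I$. Hence either $I\ge1/4$ or
$\lambda/4\le2\mathcal E+2I$. Since $w\to\infty$, in both cases
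$\mathcal E$ is bounded below by a positive constant.
\end{proof}

From now on $\beta$ is the constant of Lemma~\ref{count} for this
$\lambda'$, and $T=12L/\beta\ge24L$. If $X$ is good, or is obtained from
a good cover by switching, then
\begin{equation}\label{mixed}
ce^t/n^2\le N(P,Q;t)\le Ce^t/n^2\qquad(P,Q\in\hX,\ t\ge T/4).
\end{equation}
A closed geodesic of length at most $T$ through $B(P,1)$ is freely
homotopic to a loop at $P$ of length at most $T+2$. So, for the same
covers and any $E\subset\hX$,
\begin{equation}\label{reverse}
\#\{\text{twins of length at most $T$ meeting $E$}\}
\le C\size(E)\,e^T/n^2 .
\end{equation}

We need a matching lower bound for wide twins with a prescribed
direction. An oriented line in $\HH$ is {\em close} to a unit vector $V$
if, at the foot of the perpendicular from the base point of $V$, its
tangent vector is within $\delta$ of $V$ in the unit tangent bundle.
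Here $\delta<1/10$ is a fixed constant, small enough for the following
two properties. First, the closed right half-planes of all lines close
to $V$ lie in one closed half-plane, and the same holds on the left.
Second, each such line crosses the line normal to $V$ at its base point,
within distance $1$ of that point and at an angle at least $\pi/3$. A
parametrised closed geodesic {\em starts close to} a vector if some lift
of it is close to a lift of the vector, with the foot at time $0$.

We construct twins from geodesic loops with prescribed end directions.
Such loops are a standard tool; see for instance~\cite{KM}.

\begin{lemma}\label{loops}
Fix $\delta'>0$. Let $X$ be good, and let $V$ be a unit vector at
$P\in\hX$. There are at least $ce^T/n^2$ arcs from $P$ to $P$, with
length in $[T-C,T]$, whose initial and final directions are within an
angle $\delta'$ of $V$. Here $c$ and $C$ may depend on $\delta'$.
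\end{lemma}

\begin{proof}
Lift $P$ and $V$ to $\HH$, keeping their names. Let $P^+$ and $P^-$ be
the points at distance $K$ from $P$ in the directions $V$ and $-V$,
where $K$ is a large constant, and put $t=T-2K$. By~\eqref{mixed}, at
least $ce^t/n^2$ elements $g\in\pi_1(\hX)$ satisfy
$t-C\le d(P^+,gP^-)\le t$, with $c$ and $C$ independent of $K$. For
these, $T-4K-C\le d(P,gP)\le T$.

If the angle at $P$ between $V$ and the direction of $gP^-$ exceeds
$\delta'/2$, then~\eqref{triangle} gives
$d(P,gP^-)\le t-K+C(\delta')$. By~\eqref{mixed}, this holds for at most
a quarter of our elements if $K$ is large. The same applies to the angle
at $gP$ between $-gV$ and the direction of $P^+$. Replacing $gP^-$ by
$gP$, or $P^+$ by $P$, changes these angles by $o(1)$. So for the
remaining $g$ the segments from $P$ to $gP$ project to the required
arcs.
\end{proof}

The next lemma shows that most of these loops have no short-cut. It is
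our counterpart of the first moment argument in~\cite{BHOPW}. For
related results on simple geodesics in expanding surfaces,
see~\cite{DS}.

\begin{lemma}\label{supply}
There is a constant $\delta_0>0$ with the following property. Let $X$ be
good, let $v$ be a unit tangent vector of $\Sigma$, let $S,U\subset X$
with $\size(S)\le L^4$, and let $1\le t_0\le L$. Let $\cP$ be a set of
at least $n/2$ points of $\hX$ over the base point of $v$. Suppose that
\begin{itemize}
\item[(a)] for each $(p,q)\in\cP$, the points $p$ and $q$ are thick, and
$d(p,q)$, $d(p,S)$ and $d(q,S)$ are at least $D$;
\item[(b)] with probability at least $1-\delta_0$, neither coordinate of
a random ray from a uniform point of $\cP$ comes within distance $1$ of
$U$ during $[t_0,T]$.
\end{itemize}
Then there are at least $c|\cP|e^T/n^2$ pairs $(P,\gamma)$, where
$P\in\cP$ and $\gamma$ is a wide twin with $T/2\le|\gamma|\le T$, such
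that
\begin{itemize}
\item[(i)] $\gamma$ starts close to the lift of $v$ at $P$;
\item[(ii)] $\gamma_1$ and $\gamma_2$ are at distance more than $2w$
from $S$;
\item[(iii)] $\gamma_1(t),\gamma_2(t)\notin U$ for
$t_0\le|t|\le|\gamma|/2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $P\in\cP$, let $\cL_P$ be the set of loops given by
Lemma~\ref{loops} for the lift of $v$ at $P$. Extend each
$\sigma\in\cL_P$ periodically, with $\sigma(0)=P$. Its lift to $\HH$
consists of long segments that turn through angles at most $2\delta'$.
By the closing lemma, if $\delta'$ is small enough, the closed geodesic
$\gamma$ freely homotopic to $\sigma$ has $T/2\le|\gamma|\le T$ and
satisfies (i). Moreover, the corresponding lifts satisfy
$d(\gamma(t),\sigma(t))\le1/2$ for $|t|\le|\sigma|$. If $\gamma$ is
wide, only one of its lifts passes within distance $1$ of a given lift
of $P$, and so $(P,\gamma)$ determines $\sigma$. It remains to bound the
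number of loops for which $\gamma$ is not wide or violates (ii) or
(iii).

Two directions $\theta,\theta'$ at $P$ define a {\em broken line}
$\rho=(\rho_1,\rho_2)$: for $t\ge0$, the points $\rho(t)$ and $\rho(-t)$
follow the rays in the directions $\theta$ and $\theta'$. A {\em
short-cut} is a path in $X$ of length at most $4w$ from $\rho_a(s)$ to
$\rho_b(s')$, where $a,b\in\{1,2\}$ and $|s|,|s'|\le T$. When $a=b$ we
require that it is not homotopic to the part of $\rho_a$ between $s$ and
$s'$. Call $\rho$ {\em defective} if it has a short-cut, or if one of
its coordinates comes within $4w$ of $S$ during $[-T,T]$.

\medskip
\noindent{\bf Claim 1:\ }{\em For independent uniform $P\in\cP$,
$\theta$ and $\theta'$, the broken line is defective with probability at
most $e^{-cR}$.}
\medskip

By (a), a visit to the $4w$-neighbourhood of $S$ can only occur at a
time $t$ with $|t|\ge D/2$. This neighbourhood has size at most
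$CL^4e^{4w}$. Corollary~\ref{ray}, applied in $X$ to a single starting
point, bounds the probability of a visit by $e^{-cD}$.

Next consider a short-cut with $|s-s'|<2R$. If $a=b$, then
$N^*(\rho_a(s);3R)\ge1$. Since $\rho_a(0)$ is thick, $|s|\ge D/3$, and
by~\eqref{thin} and Corollary~\ref{ray} this has probability at most
$e^{-cD}$. If $a\ne b$, then $\rho(s)$ lies in the set
$\{(z_1,z_2)\in\hX:d(z_1,z_2)\le3R\}$, which has size at most
$Cne^{3R}$. Again $|s|\ge D/3$, since $d(p,q)\ge D$. We apply
Corollary~\ref{ray} in $\hX$ to the whole of $\cP$. As $|\cP|\ge n/2$,
the probability is at most
$$C\big(Te^{3R}/n+e^{3R/2-\beta D/3}\big)\le e^{-cD}.$$

Finally let $|s-s'|\ge2R$. By symmetry assume $|s|\le s'$, and fix the
integer parts $j$ of $|s|$ and $j'$ of $s'$. Suppose that $s\ge0$.
Divide the circle of directions into equal intervals of length between
$e^{-j}/2$ and $e^{-j}$, and condition on $P$ and on the interval
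containing $\theta$. Up to a bounded distance, this determines
$\rho_a(s)$ and the lift to $\HH$ of $\rho_b(j)$. During $[j',j'+1]$,
the ray $\rho_b$ has to visit one of $O(e^{4w})$ specified unit balls.
By Lemma~\ref{count}, at most
$Ce^{j'-j}(n^{-1}+e^{-\beta(j'-j)})$ lifts of each ball are within
reach. Each lift is visited with conditional probability $O(e^{j-j'})$.
The conditional probability of the short-cut is thus
$O(e^{4w-\beta R})$. If $s<0$, then $s'\ge R$. We condition on $P$ and
$\theta'$, and obtain the same bound using the whole circle of
directions $\theta$. There are $O(T^2)$ choices of $j$ and $j'$, and
Claim~1 follows.

\medskip
Let $i,j\ge0$ be integers with $i+j\le2T/3+2$. Divide the pairs
$(\theta,\theta')$ of directions at $P$ into equal boxes, with one side
between $e^{-i}/2$ and $e^{-i}$ and the other between $e^{-j}/2$ and
$e^{-j}$. Broken lines from the same box stay within $1/2$ of each other
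in $\HH$ during $[-j,i]$. On this interval, a loop $\sigma\in\cL_P$
coincides with the broken line given by its initial direction and its
reversed final direction. We assign $\sigma$ to the box of this broken
line.

\medskip
\noindent{\bf Claim 2:\ }{\em A union of boxes of total measure $\eps$
is assigned at most $C\eps e^T/n^2$ loops.}
\medskip

For the loops in one box, the parts over $[0,i]$ and $[-j,0]$ stay
within $1/2$ of two fixed arcs. Such a loop is determined by the
homotopy class of a path of length at most $T-i-j+1$ between the far
ends of these arcs. By~\eqref{mixed} there are at most
$Ce^{T-i-j}/n^2$ such classes. This proves Claim~2.

\medskip
Suppose that $\gamma$ is not wide. Two normal segments with a common
endpoint then form a path of length at most $2w$ from some $\gamma_a(s)$
to some $\gamma_b(s')$. If $a=b$, this path is not homotopic to any part
of the periodic curve $\gamma_a$ between parameters congruent to $s$ and
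$s'$, because distinct normals to a line in $\HH$ do not meet. The
parameters $0,s,s'$ divide $\mathbb R/|\gamma|\mathbb Z$ into three
intervals. Deleting the longest, we may take $s,s'\in[-j,i]$ for some
$i,j$ as above. Every broken line in the box of $\sigma$ then has a
short-cut. Similarly, if (ii) fails, then for suitable $i,j$ every
broken line in the box of $\sigma$ is defective. By the two claims,
these events account for at most
$CT^2e^{-cR}|\cP|e^T/n^2=o(|\cP|e^T/n^2)$ pairs $(P,\sigma)$.

If (iii) fails, take $(i,j)=(\lceil T/2\rceil,0)$ or
$(0,\lceil T/2\rceil)$. Every broken line in the box of $\sigma$ then
has a ray with a coordinate that comes within distance $1$ of $U$ during
$[t_0,T]$. By (b) and Claim~2, this accounts for at most
$C\delta_0|\cP|e^T/n^2$ pairs. The lemma follows on choosing $\delta_0$
small.
\end{proof}

\section{Joining two balls}\label{upper}

Fix a Riemannian metric $\mm$ on $\Sigma$ and a unit vector $v$ at $o$.
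A switch will join a path that reaches $\gamma_1$ from the left to a
path that reaches $\gamma_2$ from the right. The following lemma lets us
prescribe the sides.

\begin{lemma}\label{steer}
There is a constant $C_1$ with the following property. Let $X$ be
connected, $x\in X$ and $r\ge0$. There is a set $A\subset F$ with
$|A|\ge c\area B_\mm(x,r)$ such that the following holds for each
$p\in A$. Given a line in $\HH$ close to a lift of $v$ over $p$, there
is a path of $\mm$-length at most $r+C_1$ from a lift of $x$ to the
corresponding foot on the line, which lies strictly to the left of the
line except at its end. The same holds with `right' in place of `left'.
\end{lemma}

\begin{proof}
Let $\tilde v$ be the lift of $v$ at $\tilde o$, and let $H_0$ be a
closed half-plane containing the closed right half-planes of all lines
close to $\tilde v$. Given a half-plane $H$, some $g\in\Gamma$ maps
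$H_0$, together with its ideal boundary, into the interior of $H$ in the
closed disc. Indeed, pairs of fixed points of hyperbolic elements are
dense in $\partial\HH\times\partial\HH$. So we can take a high power of
an element whose attracting point is inside the ideal boundary of $H$
and whose repelling point is outside that of $H_0$. The same $g$ works
for all half-planes near $H$. Half-planes with a marked point on the
bounding line form a compact space modulo $\Gamma$. Hence $g$ can always
be chosen with $g\tilde o$ at a bounded distance from the marked point.

Let $z\in B_\mm(x,r)\setminus\{x\}$, and lift an $\mm$-shortest path
from $x$ to $z$ to a path from $\tilde x$ to $\tilde z$. By the Morse
lemma, it stays within a constant distance $K$ of the segment
$[\tilde x,\tilde z]$. Prolong this segment by $K+1$ beyond $\tilde z$,
and let $H$ be the half-plane beyond the normal at the new endpoint. The
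path avoids $H$. Choose $g$ as above, with that endpoint marked, and let
$p\in F$ be the image of $g\tilde o$. The path lies strictly to the left
of every line close to $g\tilde v$. We continue it along the segment
from $\tilde z$ to the foot on the line. This segment has bounded
length, and it stays on the left by convexity.

Let $A$ consist of all points $p$ obtained in this way. Each $z$ is at a
bounded distance from $A$, so $|A|\ge c\area B_\mm(x,r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{join}]
Let $k=\lceil10L\rceil$, $\mu=Kk$ and $M=\sqrt{\mu n}$, where the large
constant $K$ will be chosen last. For connected $X$ and $x\in F$, let
$r(x)$ be the least integer with $\area B_\mm(x,r(x))\ge M$. Then
$2\le r(x)\le Cn$. It suffices to prove that a.a.s.
\begin{equation}\label{goal}
d_\mm(x,y)\le r(x)+r(y)+2C_1\qquad\text{for all }x,y\in F,
\end{equation}
since moving a centre to $F$ costs only a constant.

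Fix labels $x,y$ and integers $r,s$. Let $\mathcal B$ be the set of good
covers with $r(x)=r$, $r(y)=s$ and $d_\mm(x,y)>r+s+2C_1$. For
$X\in\mathcal B$ put
$$U=B_\mm(x,r+C_1)\cup B_\mm(y,s+C_1).$$
The size of an $\mm$-ball of radius at least $1$ is at most a constant
times its area. So $\size(U)\le CM$, by the minimality of $r$ and $s$.
Let $A_x$ be the set of Lemma~\ref{steer} for $x$, $r$ and the left
side, and let $A_y$ be the set for $y$, $s$ and the right side. Both
have at least $cM$ elements. By Corollary~\ref{ray}, a random ray from a
uniform point of either set comes within distance $1$ of $U$ during
$[t_0,T]$ with probability at most $Ce^{-\beta t_0}+o(1)$. Fix a
constant $t_0\ge1$, independent of $K$, that makes this less than
$\delta_0/4$.

We choose a wide sequence of $k$ twins, one at a time. At each step let
$S$ be the union of the curves already chosen, and let $\cP$ be the set
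of pairs in $A_x\times A_y$ satisfying condition (a) of
Lemma~\ref{supply}. Only $n^{o(1)}$ points of $F$ fail to be thick, or
lie within $D$ of $S$ or of a given point. Hence
$|\cP|=(1-o(1))|A_x||A_y|\ge c\mu n\ge n/2$, and condition (b) holds.
The lemma gives at least $c\mu e^T/n$ pairs $(P,\gamma)$. For each of
them $\gamma_1(0)\in U$, by Lemma~\ref{steer}. By (iii), all points $P$
paired with a given twin therefore lie within a bounded distance of each
other. So there are at least $c\mu e^T/n$ choices of twin at each step,
and at least
\begin{equation}\label{forward}
(c\mu e^T/n)^k
\end{equation}
sequences in all. We call these sequences {\em admissible} for $X$.

Switch $X$ along an admissible sequence to obtain $X'$. Define the set
of joins
$$J(X')=B_\mm(x,r+C_1)\cap B_\mm(y,s+C_1),$$
where the balls are now taken in $X'$. Note that this set depends only
on $X'$ and the fixed $x,y,r,s$.

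\medskip
\noindent{\bf Claim 3:\ }{\em For each twin $\gamma$ of the sequence,
$\gamma_1'(0)\in J(X')$. Moreover, $\size J(X')\le Ck$.}
\medskip

By (iii), every point $z$ on the curves in $X$ is within $2t_0$ of a
point outside $U$. So, for some constant $C_2$,
\begin{equation}\label{depth}
d_\mm(x,z)\ge r+C_1-C_2,\qquad d_\mm(y,z)\ge s+C_1-C_2 .
\end{equation}
Consider the path from $x$ to $\gamma_1(0)$ given by Lemma~\ref{steer}.
By~\eqref{depth}, it can meet the curves only in a final part of bounded
length. The lift of that part is within distance less than $w$ of the
chosen lift of $\gamma_1$, so it meets no other lift of any curve. Thus
the path meets the curves only at its end, and it arrives from the left.
In the same way, the path from $y$ first meets the curves at
$\gamma_2(0)$, arriving from the right. Both paths survive in $X'$,
where they end at $\gamma_1'(0)$. This proves the first assertion.

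Now let $z\in J(X')$, and take $\mm$-shortest paths in $X'$ from $x$ and
from $y$ to $z$. At least one of them meets a seam, since
$d_\mm(x,y)>r+s+2C_1$ in $X$. Suppose it is the path from $x$; the other
case is the same. Up to its first meeting with a seam, it is a path in
$X$ contained in $U$. By (iii), this initial part ends at $\gamma_a(t)$
for some twin, some $a$ and some $|t|<t_0$. By~\eqref{depth}, the rest
of the path has $\mm$-length at most $C_2$. So $z$ is at a bounded
distance from one of the $2k$ points $\gamma_1'(0),\gamma_2'(0)$. This
proves Claim~3.

\medskip
Fix a cover $X'$ that arises in this way. The points of $\widehat{X'}$
whose first coordinate is in $J(X')$ form a set of size at most $Ckn$.
By Claim~3, every switched twin meets this set, whichever
$X\in\mathcal B$ and admissible sequence it came from.
By~\eqref{reverse}, at most $(Cke^T/n)^k$ switched sequences occur in
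$X'$. Since switching is injective, comparison with~\eqref{forward}
gives
$$\frac{|\mathcal B|}{|\Hom(\Gamma,S_n)|}\le\Big(\frac{Ck}{\mu}\Big)^k
=\Big(\frac CK\Big)^k ,$$
where $C$ does not depend on $K$. For $K\ge eC$ this is at most
$n^{-10}$. There are $O(n^4)$ choices of $x,y,r,s$, and $X$ is a.a.s.\
good. This proves~\eqref{goal}.
\end{proof}

It remains to see how quickly balls reach the required area.

\begin{proof}[Proof of the upper bounds in Theorem~\ref{main}]
For (i) we use the wave equation, which plays the role of the Chebyshev
polynomials in the diameter bound of~\cite{LPS}. Let $x\in X$ and
$0\le t\le L$. Take a smooth function $f$ supported in $B(x,\eta/3)$
with $\int f=1$ and $\|f\|\le C$. With $\Delta$ the nonnegative
Laplacian, put
$$u=\cos\big(t\sqrt{\Delta-1/4}\big)f .$$
By finite propagation speed, $u$ is supported in $B(x,t+1)$. Also
$\int u=\cosh(t/2)$. The projection of $f$ to the functions lifted from
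$\Sigma$ has squared norm $\|f\|^2/n$, and on these functions the
operator has norm $\cosh(t/2)$. By (C), a.a.s.\ the spectrum of $\Delta$
on their orthogonal complement is at least $\frac14-L^{-2}$, and then
the operator has norm at most $\cosh1$ there. Hence $\|u\|\le C$. By the
Cauchy--Schwarz inequality,
$$\area B(x,t+1)\ge\Big(\int u\Big)^2\big/\|u\|^2\ge ce^t$$
for all such $x$ and $t$. Theorem~\ref{join}, with
$r=s=\frac12(L+\log L)+C$, now gives $\diam X\le L+\log L+C$.

For (ii), let $0<\eps<\min(h,1)/4$. For a constant $t$, put
$G=\{g\in\Gamma:d_\mm(\tilde o,g\tilde o)\le t\}$ and
$a=\sum_{g\in G}g$. Then $|G|=e^{(h+o(1))t}$ as $t\to\infty$. By the
rapid decay property of $\Gamma$~\cite{Jol}, the norm of $a$ on
$\ell^2(\Gamma)$ is at most $Ct^C|G|^{1/2}$ for $t\ge1$. By (B), a.a.s.\
a bound of the same form holds for $\phi(a)$ on functions of mean zero.
For nonempty $A\subset F$, let $A'$ be the set of points of $F$ within
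$\mm$-distance $t$ of $A$. The function $\phi(a)1_A$ is supported on
$A'$ and has sum $|G||A|$. Therefore
$$|G|^2|A|^2\le|A'|\big(|G|^2|A|^2/n+Ct^C|G||A|\big).$$
If $t$ is large in terms of $\eps$, this gives
$|A'|\ge\min(n/2,\,e^{(h-\eps)t}|A|)$. By iteration, every $\mm$-ball of
radius $(\frac12+\eps)L/(h-\eps)+O(t)$ has area at least
$cn^{1/2+\eps}$. Theorem~\ref{join} gives
$\diam_\mm X\le(1+2\eps)L/(h-\eps)+O(t)$ a.a.s., and $\eps$ is
arbitrary.
\end{proof}

\section{Distant pairs}\label{lower}

We now use switchings to destroy all the joins between a typical pair of
points.

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}(i)]
Let $\ell=L+\log L-K$ and $\mu=e^\ell/n=e^{-K}L$, where the constant
$K>0$ will be chosen last. Let $\mathcal B$ be the set of good covers of
diameter at most $\ell$. We must show that
$|\mathcal B|=o(|\Hom(\Gamma,S_n)|)$.

Put $t_0=L^{4/5}$ and $r=L/2+2D$. For $X\in\mathcal B$ and $x\in F$, let
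$E_x$ be the set of points $z\in X$ with at least one of the following
properties:
\begin{itemize}
\item[(1)] $z$ is not thick;
\item[(2)] $N(x,z;L/2+4t_0)\ge2$;
\item[(3)] with probability more than $\delta_0/4$, a random ray from
$z$ comes within distance $1$ of $B(x,r)$ during $[t_0,T]$.
\end{itemize}
Call a pair $(x,y)\in F^2$ {\em typical} if
$$d(x,y)\ge L-\log L,\quad N(x,y;\ell)\le L^2,\quad
d(y,E_x)>r,\quad d(x,E_y)>r .$$

\medskip
\noindent{\bf Claim 4:\ }{\em All but $o(n^2)$ pairs are typical.}
\medskip

The first two conditions fail for $O(n^2/L)$ pairs, because
$\sum_{y\in F}N(x,y;t)\le Ce^t$. By~\eqref{gooddef}, all but $O(n/L)$
points $x\in F$ satisfy $N^*(x;t)\le L^{K_0+2}e^t/n$ for every integer
$0\le t\le2L$. Fix such an $x$. Every nontrivial geodesic loop at $x$
has length at least $L-O(\log L)$, and only $n^{o(1)}$ of them have
length at most $L+8t_0$. By~\eqref{triangle}, a point with property (2)
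is within $5t_0$ of one of these loops. So the points with property (1)
or (2) form a set of size $n^{o(1)}$.

If $\cP$ is a nonempty $\eta$-separated set of points with property (3),
then Corollary~\ref{ray} gives
$$\delta_0/4\le o(1)+Ce^{-\beta t_0}\sqrt{e^r/|\cP|}.$$
Hence $\size(E_x)\le Ce^{r-2\beta t_0}+n^{o(1)}$. The number of $y\in F$
within distance $r$ of $E_x$ is therefore at most
$Cne^{4D-2\beta t_0}+n^{1/2+o(1)}=o(n)$. The last condition is
symmetric, and Claim~4 follows.

\medskip
Fix $X\in\mathcal B$ and a typical pair $(x,y)$. Let
$\alpha_1,\dots,\alpha_k$ be the arcs of length at most $\ell$ from $x$
to $y$, so that $1\le k\le L^2$. Let $p_i$ be the midpoint of
$\alpha_i$. It is within $\ell/2\le r$ of both $x$ and $y$, so
$p_i\notin E_x\cup E_y$. In particular, the two halves of $\alpha_i$ are
the only arcs of length at most $L/2+4t_0$ from $p_i$ to $x$ and to $y$.
It follows that
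\begin{equation}\label{apart}
d(p_i,p_j)>3t_0\qquad(i\ne j).
\end{equation}
Indeed, otherwise a shortest path from $p_i$ to $p_j$, followed by
either half of $\alpha_j$, would be homotopic to the corresponding half
of $\alpha_i$. Then $\alpha_j$ would be homotopic to $\alpha_i$.

Put $U=B(x,r)\cup B(y,r)$. We choose twins $\gamma^1,\dots,\gamma^k$ in
turn, so that they form a wide family and
\begin{equation}\label{meetU}
\gamma^i_2\text{ avoids }U,\qquad
\gamma^i_1(t)\notin U\text{ for }t_0\le|t|\le|\gamma^i|/2 .
\end{equation}
At step $i$, let $S$ be the union of the earlier curves. Let $v$ be the
projection to $\Sigma$ of the unit normal to $\alpha_i$ at $p_i$ that
has the half leading to $x$ on its left. Let $\cP$ consist of the pairs
$(p_i,q)\in\hX$ with $q$ thick and $d(q,U\cup S)\ge2t_0$. Then
$|\cP|\ge n-n^{1/2+o(1)}$. The ball $B(p_i,D)$ lies in $U$, so it misses
$S$ by~\eqref{apart} and~\eqref{meetU}. Thus condition (a) of
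Lemma~\ref{supply} holds. In condition (b), the first coordinate fails
with probability at most $\delta_0/2$, since $p_i\notin E_x\cup E_y$.
The second fails with probability $o(1)$, by Corollary~\ref{ray}. So the
lemma applies, and its twins satisfy~\eqref{meetU}. The first curve of a
wide twin passes near $p_i$ only once, so each twin is paired with
$O(1)$ points of $\cP$. There are thus at least $c_0e^T/n$ choices for
$\gamma^i$, where $c_0>0$ does not depend on $K$.

Within the family, $\gamma^i$ is the only twin whose first curve passes
within distance $1$ of $p_i$. We therefore obtain at least
$(c_0e^T/n)^k$ distinct unordered wide families, which we call {\em
admissible} for $(X,x,y)$. Let $X'$ be the result of switching along one
of them.

\medskip
\noindent{\bf Claim 5:\ }{\em In $X'$ we have $d(x,y)>\ell$, and every
switched twin meets the set
$$E=\{(z_1,z_2)\in\widehat{X'}:\ d(x,z_1)\le\ell/2+1,\
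d(y,z_2)\le\ell/2+1\}.$$}

Lift $\alpha_i$ to a segment $[\tilde x_i,\tilde y_i]$ in $\HH$, and let
$\Lambda_i$ be the lift of $\gamma^i_1$ that is close to the normal at
its midpoint. This line crosses the segment within distance $1$ of the
midpoint, with $\tilde x_i$ on its left and $\tilde y_i$ on its right.
By~\eqref{triangle}, both points are at distance at least
$|\alpha_i|/2-C\ge L/2-\log L$ from $\Lambda_i$.

Consider a path in $X$ of length at most $r$ from $x$ to one of the
curves. By~\eqref{meetU}, it ends at some $\gamma^i_1(t)$ with
$|t|<t_0$. Continuing along the curve to $\gamma^i_1(0)$ and then to
$p_i$ gives a path of length at most $L/2+4t_0$, which must be homotopic
to the first half of $\alpha_i$. So the original path lifts to a path
from $\tilde x_i$ to $\Lambda_i$. Its length is therefore at least
$L/2-\log L$, and if it meets the curves only at its end, it arrives at
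$\gamma^i_1$ from the left. The same holds for paths from $y$, which
arrive from the right. In particular, all the curves are at distance at
least $L/2-\log L$ from $x$ and from $y$.

It follows that $\alpha_i$ can meet the curves only within $2\log L$ of
its midpoint. By wideness, it meets them only where its lift crosses
$\Lambda_i$. In $X'$, the two parts of $\alpha_i$ end on the first and
second curves of the $i$th switched twin, at equal parameters. So this
twin meets $E$.

Suppose that $X'$ has a path of length at most $\ell$ from $x$ to $y$.
If it avoids the seams, it is a path in $X$ homotopic to some
$\alpha_i$. Its lift must then cross $\Lambda_i$, which is a
contradiction. Otherwise, split it at its first and last meetings with
the seams. The first and last parts are paths in $X$, and each has
length at least $L/2-\log L$. Hence each has length at most
$L/2+2\log L\le r$, and the middle part has length at most $3\log L<w$.
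The first part reaches the left side of some $\gamma^i_1$, which in $X'$
belongs to the first curve of a switched twin. The last part leaves from
the right side of some $\gamma^j_1$, which belongs to the second curve
of a switched twin. So the middle part connects two different seams.
This is impossible, since their collars are disjoint, and Claim~5 is
proved.

\medskip
Give an admissible family of $k$ twins the weight $(c_0e^T/n)^{-k}$. By
Claim~4, the total weight over all $X\in\mathcal B$, all typical pairs
and all admissible families is at least $|\mathcal B|n^2/2$.

We bound the same total after switching. Fix a cover $X'$ that occurs,
and one way of obtaining it from some $X\in\mathcal B$. If
$d(x,y)>\ell$ in $X'$, then a shortest path from $x$ to $y$ in $X$ meets
the curves of this switching. These curves have size $O(L^3)$. Choosing
a unit ball on them, and the integer part of its distance from $x$, we
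see that there are at most $CL^3\ell e^\ell\le CnL^5$ such pairs
$(x,y)\in F^2$. By Claim~5, no other pair occurs with $X'$.

For each of these pairs, the set $E$ in Claim~5 has size at most
$Ce^\ell=C\mu n$. By~\eqref{reverse}, it meets at most $C\mu e^T/n$
twins of length at most $T$. Since switching is injective, the total
weight sent to $(X',x,y)$ is at most
$$\sum_{k\ge1}\frac{(C\mu e^T/n)^k}{k!}\,(c_0e^T/n)^{-k}\le e^{C_3\mu},$$
where $C_3$ does not depend on $K$. Choose $K$ so that
$C_3e^{-K}\le1/2$. Then $e^{C_3\mu}\le\sqrt n$, and
$$\frac{|\mathcal B|}{|\Hom(\Gamma,S_n)|}
\le\frac{CnL^5\sqrt n}{n^2}=o(1).$$
This completes the proof of Theorem~\ref{main}.
\end{proof}

\section{Final remarks}\label{final}

The switching arguments use only the uniform distribution on covers and
the two properties in~\eqref{gooddef}. In particular, any fixed spectral
gap for the pair cover is enough for Theorem~\ref{join} and for the
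lower bound. The sharp results (B) and (C) enter only in estimating the
areas of balls.

For a general metric we have not found the second term. We expect the
diameter to be $h^{-1}(\log n+\log\log n)+O(1)$. By Theorem~\ref{join},
the upper bound would follow if a.a.s.\ every $\mm$-ball of radius $r$
had area at least $ce^{hr}$, for $1\le r\le\frac23h^{-1}\log n$.

The limiting distribution of the number of geodesics between two random
vertices of a random regular graph is found in~\cite{BHOPW}. Our
switching loses a constant factor for each join, so it does not give
results of that precision. We do not know whether
$\diam X-\log n-\log\log n$ converges in distribution.

Finally, the switching depends on the fact that a long random closed
geodesic in $X$ is usually simple and locally separates the surface. It
is natural to ask for a substitute that applies to random permutation
representations of other hyperbolic groups.

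\end{document}
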